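\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\area}{area}

\title{Phase coexistence for canonical Gibbs measures with a short-range pair potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

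\begin{document}

\begin{abstract}
We prove a first-order phase transition for identical particles in the plane that interact through a radial pair potential of range at most $\sqrt2$ hard-core diameters. The potential has an attractive well that is nearly flat and has its deepest points in a short interval. The result covers an open dense set of continuous wells around the square well of any range between $1.3$ and $\sqrt2$, as well as step potentials and smooth potentials. At every sufficiently low temperature, the density jumps from an exponentially small value to at least $1/2$. Consequently, the canonical free energy has an affine piece, the Gibbs measure is not unique, and macroscopic deviations of the density have no cost at volume order. The proof uses no mean-field limit, no symmetry between the phases and no expansion for the dense phase. Its main ingredients are a geometric construction that joins two arbitrarily oriented crystals while breaking almost no bonds, and an entropy inequality that lets us refill any region with a sample of the Gibbs measure itself.
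\end{abstract}

\maketitle

\section{Introduction}

Large deviation principles (LDPs) reduce the macroscopic behavior of a Gibbs point process to a variational problem. This theory goes back to Georgii and Zessin \cite{GZ,G94,G95}. Recently, Hirsch and Petr\'akov\'a \cite{HP} derived LDPs for several classes of canonical Gibbs processes, in which the number of points is fixed. Such results leave open what the minimizers of the rate function look like. For particles that repel at short distances and attract at slightly larger ones, one expects that at low temperature a dilute gas coexists with a condensed phase. Proving this for a reasonable pair potential is a long-standing problem, see \cite{Simon,LMP,HJLP}.

The known first-order transitions in the continuum rely on additional structure. The Widom--Rowlinson model has a symmetry between two species \cite{Ru71}. Lebowitz and Penrose \cite{LP} let the range of the attraction tend to infinity. Lebowitz, Mazel and Presutti \cite{LMP} keep the range finite but large and add a four-body repulsion. Dereudre and Renaud-Chan \cite{DRC} treat many-body energies that saturate at high density. Among the results for pair potentials, that of Johansson \cite{Jo} needs a slowly decaying tail on the line, and the radial potentials constructed by OpenAI \cite{OA} in three dimensions have infinite range. He, Jauslin, Lebowitz and Peled \cite{HJLP} obtain a finite range, but their potential depends on a fixed partition of space into large boxes. To our knowledge, no first-order transition has been established for a radial pair potential of finite range in Euclidean space.

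We establish one in the plane, for potentials so short-ranged that a particle interacts with at most eight others. There are three results.
\begin{enumerate}
\item For every potential in the class of Definition \ref{def:well} and at every sufficiently low temperature, the density jumps as a function of the activity (Theorem \ref{thm:main}).
\item In the canonical ensemble, this gives an interval of densities on which the free energy is affine and density deviations have subexponential cost (Corollary \ref{cor:can}).
\item The class contains an open dense set of continuous wells around the square well. It also contains potentials that differ from the square well by an arbitrarily small amount on an arbitrarily short interval (Section \ref{sec:ex}).
\end{enumerate}
We do not reach the exactly flat square well, the Lennard-Jones potential or dimension three. We also make no claim about long-range order in the dense phase.

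The difficulty is the dense phase. It is locally a crystal of arbitrary position and orientation, and no convergent expansion is available for it. We avoid describing it. To show that a void is unlikely, we fill the void with an independent sample of the Gibbs measure. By Shearer's inequality \cite{CGFS}, this sample has at least the optimal free energy per unit area, whatever the shape of the void. The operation replaces a free surface by a grain boundary between two unrelated crystals. For sticky disks this gains nothing, since a generic grain boundary costs as much as two free surfaces \cite{FKS}. We show that for a well of relative width $1.3$, two crystals can be joined with arbitrarily few broken bonds per unit length. The construction uses arrays of dislocations, in the spirit of Read and Shockley \cite{RS}, whose cores keep all bonds intact.

The remaining tools are classical. The use of planarity to bound the energy goes back to Heitmann and Radin \cite{HR}. Our local version is a variant of the Gauss--Bonnet decomposition of De Luca and Friesecke \cite{DF}, see also \cite{DD}. The gas is treated by Pirogov--Sinai theory \cite{PS}, with Zahradn\'ik's distinction between stable and unstable contours \cite{Za}. Since refilling is useful only if the Gibbs measure is already dense, we close the argument by continuity in the activity.

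Section \ref{sec:model} states the results. Section \ref{sec:proof} proves Theorem \ref{thm:main}, assuming the refilling estimate. That estimate is proved in Section \ref{sec:fill}, and the geometric construction behind it is given in Section \ref{sec:glue}. Section \ref{sec:cor} contains the proof of Corollary \ref{cor:can}.

\section{Model and main results}\label{sec:model}

\subsection{Notation and model description}

A \emph{packing} is a finite subset $\om$ of the plane, or of a large flat torus, whose points have mutual distances at least $1$. We call these points particles and write $N(\om)$ for their number. The disk with center $y$ and radius $r$ is $D(y,r)$. Integrals over configurations in a region $\Lambda$ refer to the Lebesgue--Poisson measure,
\[
\int \phi(\om)\dd\om=\sum_{k\ge0}\frac1{k!}\int_{\Lambda^k}\phi(\{x_1,\dots,x_k\})\dd x_1\cdots\mathrm dx_k,
\]
whose total mass is $e^{\area(\Lambda)}$.

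\begin{definition}\label{def:well}
Let $\delta>0$. A measurable function $v:[0,\infty)\to[-1,\infty]$ is a \textbf{$\delta$-well} if the following conditions hold.
\begin{enumerate}
\item[(A1)] $v=\infty$ on $[0,1)$ and $v=0$ on $[\sqrt2,\infty)$.
\item[(A2)] There are $1\le r_1<r_2\le\sqrt2$ with $r_2\ge1.3\,r_1$ such that $v\le-1+\delta$ on $(r_1,r_2)$ and $v\le0$ on $(r_1,\infty)$.
\item[(A3)] There is a closed interval $J\subset[r_1,r_2]$ of length at most $\delta$ such that $\inf_{r\notin J}v(r)>-1$. For every $\varepsilon>0$, the set $\{v<-1+\varepsilon\}$ contains an open interval.
\end{enumerate}
\end{definition}

The Hamiltonian is $H(\om)=\sum_{\{x,y\}\subset\om}v(|x-y|)$. At inverse temperature $\beta>0$, the \textbf{pressure} and the \textbf{canonical free energy} are
\[
p(\mu)=\lim\frac{1}{\area(\Lambda)}\log\int e^{\mu N-\beta H}\dd\om,
\qquad
f(\rho)=-\lim\frac{1}{\area(\Lambda)}\log\int_{\{N=n\}}e^{-\beta H}\dd\om .
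\]
Here $\Lambda$ runs through growing rectangles of bounded aspect ratio, and $n/\area(\Lambda)\to\rho$. The limits exist, are convex and are Legendre transforms of each other \cite[Chapter 3]{Ru69}. The pressure is unchanged if $\Lambda$ is a square torus, because deleting the particles in two strips of width $2$ changes the logarithm of the partition function only by a boundary term.

\begin{definition}
Let $W_n$ be the square torus of area $n/\rho$. The \textbf{binomial Gibbs process} with intensity $\rho$ is the law $P_n$ whose density with respect to $n$ independent uniform points in $W_n$ is proportional to $e^{-\beta H}$.
\end{definition}

This is the setting of \cite{HP}, with interaction function $V(\om)=\frac\beta2\sum_{y\in\om\setminus\{0\}}v(|y|)$.

\subsection{Main results}

\begin{theorem}[First-order transition]\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. For every $\delta$-well $v$, there are $\beta_0,c>0$ such that for every $\beta\ge\beta_0$ the one-sided derivatives of the pressure at some point $\mu_c=\mu_c(\beta)$ satisfy
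\[
\rho_-:=p'(\mu_c-)\le e^{-c\beta},\qquad \rho_+:=p'(\mu_c+)\ge\tfrac12 .
\]
Moreover, $\mu_c(\beta)/\beta\to-3$ as $\beta\to\infty$.
\end{theorem}

\begin{corollary}[Coexistence in the canonical ensemble]\label{cor:can}
In the setting of Theorem \ref{thm:main}, the following statements hold.
\begin{enumerate}
\item[(a)] $f(\rho)=\mu_c\rho-p(\mu_c)$ for all $\rho\in(\rho_-,\rho_+)$.
\item[(b)] At activity $e^{\mu_c}$, there are stationary Gibbs measures $P_-$ and $P_+$ with intensities $\rho_-$ and $\rho_+$.
\item[(c)] Suppose that $\rho-x$ and $\rho+x$ both lie in $(\rho_-,\rho_+)$. Then the binomial Gibbs process with intensity $\rho$ satisfies
\[
\lim_{n\to\infty}\frac1n\log P_n\Big(\text{the left half of $W_n$ contains }\big\lfloor\tfrac12(\rho+x)\area(W_n)\big\rfloor\text{ points}\Big)=0 .
\]
\end{enumerate}
\end{corollary}

\begin{remark}
By (c), any volume-order LDP for the density in the left half has a rate function that vanishes on a whole interval. Our proofs do not use the LDPs quoted in the introduction.
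\end{remark}

\subsection{Examples}\label{sec:ex}

Let $\delta$ be the constant of Theorem \ref{thm:main}, and let $1.3\le\la\le\sqrt2$. Multiplying $v$ by a positive constant only rescales the temperature.

\begin{example}[Continuous wells]
Let $g$ be continuous on $[1,\la]$ with $\min g=0$ and $\max g<\delta$. Consider hard disks with $v=-1+g$ on $[1,\la)$ and $v=0$ on $[\la,\infty)$. If the set of minimizers of $g$ has diameter less than $\delta$, then $v$ is a $\delta$-well. This condition is open and dense in the uniform norm. In particular, any continuous profile with a unique minimizer gives a first-order transition once a sufficiently deep square well is added to it.
\end{example}

\begin{example}[Perturbed Strauss hard-core process]
The attractive Strauss hard-core process has the square-well potential, equal to $-1$ on $[1,\la)$. Deepen the well by any sufficiently small positive amount on any interval of positive length at most $\delta$. After rescaling, the result is a $\delta$-well.
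\end{example}

\begin{example}[Smooth potentials]
Take $r_1=1.02$ and $r_2=1.38$. There are $\delta$-wells that are smooth on $(1,\infty)$, tend to $\infty$ as $r\downarrow1$, decrease to a single minimum and then increase to $0$.
\end{example}

\begin{remark}
The unperturbed square well violates (A3). Its ground states are all triangulations with edge lengths in $[1,\la)$, and we know how to join only those that are close to a lattice.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first write the energy as a sum of non-negative local terms. A \emph{bond} of a packing is a segment between two particles at distance less than $\sqrt2$. The bonds at a particle $x$ divide a small disk around $x$ into sectors. A sector is \emph{closed} if it is a corner of a triangle formed by three bonds, and \emph{open} otherwise. Put $\psi_0(x)=3$ if $x$ has no bond, and otherwise
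\[
\psi_0(x)=\frac3{2\pi}\sum_{\text{open sectors at }x}\Big(\text{angle of the sector}-\frac\pi3\Big).
\]
The \emph{excess} of $x$ is
\[
\psi(x)=\psi_0(x)+\frac12\sum_{y\text{ bonded to }x}\big(v(|x-y|)+1\big).
\]
It depends only on the particles within distance $\sqrt2$ of $x$. A particle is \emph{complete} if it has a bond and all its sectors are closed. It is \emph{regular} if, in addition, all its bonds have their length in $J$. Put
\[
\sigma=\min\Big\{\frac1{12},\ \frac12\inf_{r\notin J}(v(r)+1)\Big\}>0 .
\]

\begin{lemma}[Local excess]\label{lem:excess}
Every packing has the following properties.
\begin{enumerate}
\item[(i)] A particle has at most $8$ bonds. Bonds do not cross, and a triangle of bonds contains no further particle.
\item[(ii)] $0\le\psi_0\le3$, and $\cE(\om):=\sum_{x\in\om}\psi(x)=H(\om)+3N(\om)$.
\item[(iii)] Every incomplete particle is within distance less than $\sqrt2$ of a particle with $\psi\ge1/12$. The same holds for every irregular particle with $\psi\ge\sigma$.
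\end{enumerate}
\end{lemma}

The proofs of Lemmas \ref{lem:excess}, \ref{lem:rigid}, \ref{lem:peierls} and \ref{lem:start} are postponed to Section \ref{sec:aux}.

We use $t=\mu+3\beta$ as the variable, also in $p$. The weight of a packing is then $F(\om)=e^{tN(\om)-\beta\cE(\om)}$, and we set $F=0$ for other configurations.

The proof involves several parameters, chosen in the order
\[
\theta,\quad \eta,\quad R,\quad \delta,\quad \text{the potential }v,\quad \ell,\quad \kappa,\quad \beta,\quad L .
\]
The numbers $\theta,\eta,\delta,\kappa$ are small and $R,\ell,\beta,L$ are large, each as required by the preceding ones. Section \ref{sec:fill} specifies $\eta$ and $R$ in terms of $\theta$. The letters $C,C_1,c_1$ denote absolute constants, and $C$ may change between occurrences. We put $t_0=\kappa\beta$ and always assume that $|t|\le t_0$.

Divide the plane into square \emph{blocks} of side $\ell$, and let $T$ be the torus of $L\times L$ blocks. A block contains at most $2\ell^2$ particles. Two blocks are \emph{adjacent} if they share a side or a corner, and connectedness refers to this relation. We identify a set $A$ of blocks with its union. We write $|A|$ for the number of its blocks and $\partial A$ for the set of those adjacent to the complement. Let $\cE_A$ be the total excess of the particles of $A$ at distance more than $2$ from the complement. Put
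\[
F_A(\om)=e^{tN(\om\cap A)-\beta\cE_A(\om)}
\]
if $\om\cap A$ is a packing, and $F_A=0$ otherwise. This depends only on $\om\cap A$. Since $\psi\ge0$, we have $F\le\prod_iF_{A_i}$ for every partition into sets of blocks $A_i$.

\begin{definition}
A point $y$ of a block is \textbf{perfect} if its distance from the boundary of the block exceeds $5R$, some particle is within distance $1$ of $y$, and all particles in $D(y,4R)$ are regular. A block has \textbf{spin} $0$ if it is empty, spin $1$ if its non-perfect points have area at most $\theta\ell^2$, and spin $*$ otherwise. A block is \textbf{correct} if it and its eight neighbors all have spin $0$ or all have spin $1$. A \textbf{contour} is a connected component of the incorrect blocks.
\end{definition}

The spin of a block depends only on the particles in that block.

\begin{lemma}[Rigidity]\label{lem:rigid}
If $y$ is perfect, then there is a triangular lattice with spacing in $J$ such that every lattice point in $D(y,2R)$ is within $\eta/4$ of a particle, and conversely. Neighboring lattice points there correspond to bonded particles. Moreover, a block of spin $1$ contains at least $0.55(1-\theta)\ell^2$ particles.
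\end{lemma}

\begin{lemma}[Peierls estimate]\label{lem:peierls}
There is an absolute constant $c_1>0$ such that every contour $\Gamma$ satisfies
\[
\cE_\Gamma\ge\frac{\sigma}{25}|\Gamma|\qquad\text{and}\qquad\cE_\Gamma\ge c_1\sqrt\theta\,\ell\,k(\Gamma),
\]
where $k(\Gamma)$ is the number of blocks of spin $1$ in $\Gamma$.
\end{lemma}

Let $Z_T=\int F\dd\om$ be the partition function of the torus, and let $\PP$ be the corresponding probability measure. Put $p_L=L^{-2}\log Z_T\ge0$. Let $q_L(t)$ be the $\PP$-probability that a given block does not have spin $1$.

\begin{lemma}[Starting point]\label{lem:start}
We have $q_L(t_0)\le\theta$ and $p(t_0)\ge t_0/2$.
\end{lemma}

The next estimate is all that we need to know about the dense phase. It is proved in Section \ref{sec:fill}.

\begin{proposition}[Refilling]\label{prop:fill}
For a set $S$ of blocks of $T$, let $Y(S)$ be the integral of $F_S$ over the configurations in $S$ for which all blocks of $\partial S$ have spin $1$. There is an absolute constant $C_1$ such that $q_L(t)\le\theta$ implies
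\[
Y(S)\le\exp\big(p_L|S|+C_1\theta\beta\ell\,|\partial S|\big)\qquad\text{for all }S\subset T .
\]
\end{proposition}

We fix $\theta$ so small that $16C_1\sqrt\theta\le c_1$, and put $\tau=\sigma\beta/400$. Suppose that $\Gamma$ is a union of contours, that $S$ is disjoint from $\Gamma$, and that every block of $\partial S$ is correct, has spin $1$ and is adjacent to $\Gamma$. Then $|\partial S|\le8k(\Gamma)$. Averaging the two bounds of Lemma \ref{lem:peierls} gives
\[
\beta\cE_\Gamma\ge8\tau|\Gamma|+C_1\theta\beta\ell\,|\partial S| .
\]
The integral of $e^{tN}$ over the packings in $\Gamma$ is at most $\exp((\ell^2+2\ell^2\kappa\beta)|\Gamma|)\le e^{4\tau|\Gamma|}$. Hence, if $q_L(t)\le\theta$, such configurations contribute at most
\begin{equation}\label{eq:key}
\exp\big(p_L|S|-4\tau|\Gamma|\big)
\end{equation}
to the integral of $F_\Gamma F_S$ over the configurations in $\Gamma\cup S$.

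Next, we recall the polymer representation of the gas \cite[Chapter 7]{FV}. Let $\Gamma$ be a contour of a packing in the plane. In each component of the complement of $\Gamma$, the blocks adjacent to $\Gamma$ are correct and form a connected set. They therefore have a common spin, the \emph{label} of the component. The \emph{type} of $\Gamma$ is the label of the unbounded component. The \emph{hull} of $\Gamma$ is the union of $\Gamma$ and the bounded components. The \emph{size} of $\Gamma$ is the side, counted in blocks, of the smallest square containing it.

A \emph{polymer} is a pair $\gamma=(\Gamma,I)$, where the support $\Gamma$ is finite and connected and $I$ is a union of bounded components of its complement. Let $A(\gamma)$ be the integral of $F$ over the packings in $\Gamma\cup I$ that have $\Gamma$ as a contour, with label $1$ exactly on the components in $I$. For a finite set $V$ of blocks with connected complement, let $Z(V)$ be the integral of $F$ over the packings whose contours all lie in $V\setminus\partial V$. This is the ordinary partition function of $V$ with two layers of blocks removed. Put $\zeta(\gamma)=A(\gamma)/Z(I)$.

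Particles separated by an empty block do not interact. So, if $I_0(\gamma)$ denotes the union of the bounded components of label $0$, summing over the outermost contours gives
\[
Z(V)=\sum\prod_\gamma A(\gamma)Z(I_0(\gamma))=\sum\prod_\gamma\zeta(\gamma)\,Z(I)\,Z(I_0(\gamma)).
\]
By iteration, $Z(V)$ is the sum of $\prod\zeta(\gamma)$ over all families of polymers with disjoint and non-adjacent supports in $V\setminus\partial V$. The same identity shows that a given polymer is outermost with probability at most $\zeta(\gamma)$.

We call $\gamma$ \emph{stable} if $\zeta(\gamma)\le e^{-\tau|\Gamma|}$. Let $Z_n(V)$ be the polymer sum restricted to polymers of size less than $n$. It makes sense for every finite $V$, and also on the torus. There are at most $C^k$ polymers whose support has $k$ blocks and contains a given block. Hence the cluster expansion \cite{KP}, \cite[Chapter 5]{FV} applies for large $\tau$, see \cite{BK} for the torus. It gives the following fact. If all polymers of size less than $n$ are stable, then there is a number $g$ such that
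\begin{equation}\label{eq:cluster}
\big|\log Z_n(V)-g|V|\big|\le|\partial V|+1
\end{equation}
for all finite sets $V$ of blocks in the plane, and for all $V\subset T$ once $L$ is large in terms of $n$.

\begin{lemma}[Self-improvement]\label{lem:boot}
Suppose that at $t$ there is an unstable polymer, and let $n$ be the smallest size of one. If $L$ is large in terms of $n$ and $q_L(t)\le\theta$, then $q_L(t)\le\theta/2$.
\end{lemma}

\begin{proof}
\emph{Step 1: the gas is not optimal.} Let $(\Gamma,I)$ be an unstable polymer of size $n$. We may place it in $T$. Polymers inside $I$ have smaller size, so $Z(I)=Z_n(I)$. By \eqref{eq:key}, \eqref{eq:cluster} and $|\partial I|\le8|\Gamma|$,
\[
e^{-\tau|\Gamma|}<\zeta(\Gamma,I)\le\exp\big((p_L-g)|I|-4\tau|\Gamma|+8|\Gamma|+1\big).
\]
Thus $(p_L-g)|I|\ge|\Gamma|\ge n$. Since $|I|\le n^2$, we obtain
\begin{equation}\label{eq:gap}
p_L-g\ge1/n .
\end{equation}

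\emph{Step 2: the non-solid region at the origin.} Call a contour on $T$ \emph{small} if it fits into a square of side less than $n$, and \emph{large} otherwise. A small contour has a type and a hull, as in the plane. A large contour has at least $n$ blocks.

A block is \emph{gaseous} if it is correct with spin $0$ or lies in the hull of a small contour of type $0$. A block is \emph{solid} if it is correct with spin $1$ and not gaseous. The remaining blocks form entire contours, which we call \emph{residual}. The outer neighbors of a hull of type $0$ are correct with spin $0$. Therefore, if a gaseous block has a non-gaseous neighbor, then the former is correct with spin $0$ and the latter lies in a residual contour.

Suppose that the block at the origin does not have spin $1$. Let $U$ be its connected component among the non-solid blocks. Write $U=G\cup\Gamma$, where $G$ is gaseous and $\Gamma$ is a union of residual contours, and put $S=T\setminus U$. The blocks of $\partial S$ are solid and adjacent to $\Gamma$. The blocks of $\partial G$ are correct with spin $0$ and adjacent to $\Gamma$. All particles in $G$ lie in hulls of small contours of type $0$, so the configurations in $G$ have total weight at most $Z_n(G)$. By \eqref{eq:key}, \eqref{eq:cluster}, \eqref{eq:gap} and $p_L\ge0$, a given pair $(G,\Gamma)$ occurs with probability at most
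\begin{equation}\label{eq:pair}
e^{-p_LL^2}\,e^{g|G|+8|\Gamma|+1}\,e^{p_L|S|-4\tau|\Gamma|}\le e^{1-|G|/n-3\tau|\Gamma|}.
\end{equation}

A small residual contour has type $1$. Its outer neighbors are solid, for if one of them lay in a hull of type $0$, then so would the contour. So if $\Gamma$ contains a small contour, then $U$ lies in its hull and all contours of $\Gamma$ are small. Two different contours cannot each lie in the hull of the other. Hence either $\Gamma$ is a single small contour whose hull contains the origin, or all contours of $\Gamma$ are large.

\emph{Step 3: summation.} In the first case, $G$ is determined by $\Gamma$ and by which neighbors of $\Gamma$ belong to $G$. There are at most $k^2C^k$ pairs with $|\Gamma|=k$, and their total contribution is at most $Ce^{-\tau}$.

In the second case, we explore $U$ from the origin. At each step, take the first block, in a fixed order, that is known to lie in $U$ but has not been examined.
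\begin{itemize}
\item If it lies in $G$, then all its neighbors lie in $U$. Give this outcome the weight $e^{-1/n}$.
\item Otherwise, reveal its contour, mark the blocks of this contour as examined, and reveal which of its neighbors lie in $G$. If the contour has $k$ blocks, give this outcome the weight $e^{-\tau k}$.
\end{itemize}
The exploration determines $(G,\Gamma)$, and the product of its weights is $e^{-|G|/n-\tau|\Gamma|}$. At each step, the weights of all possible outcomes add up to at most
\[
e^{-1/n}+\sum_{k\ge n}(Ce^{-\tau})^k\le1-\frac1{2n}+\sum_{k\ge n}4^{-k}\le1 .
\]
By induction over the exploration tree, the sum of $e^{-|G|/n-\tau|\Gamma|}$ over all pairs of the second case is at most $1$. In \eqref{eq:pair}, this leaves a factor of at most $e^{1-2\tau}$ if $\Gamma\neq\emptyset$. If $\Gamma=\emptyset$, then $G=T$. Altogether, $q_L(t)\le Ce^{-\tau}+e^{1-L^2/n}\le\theta/2$.
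\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal S$ be the set of $t\in[-t_0,t_0]$ at which all polymers are stable. It is closed, because each $\zeta(\gamma)$ is continuous in $t$. Let $t_c$ be the maximum of $\mathcal S\cup\{-t_0\}$.

Suppose that $t_c\in\mathcal S$, and consider the measure with partition function $Z(V)$ for a large square $V$. A non-empty block lies in the hull of an outermost contour. This has probability at most $\sum_kk^2C^ke^{-\tau k}\le Ce^{-\tau}$. By convexity, $p'(t_c-)\le Ce^{-\tau}$. If instead $t_c=-t_0$, we use that $\cE\ge0$ implies $0\le p(t)\le e^t$ for all real $t$. Hence $p'(t_c-)\le p(t_c+1)\le e^{1-\kappa\beta}$. In both cases, $p'(t_c-)\le e^{-c\beta}$ with $c=c(v)>0$. On the other hand, Lemma \ref{lem:start} gives $p'(t_0-)\ge(p(t_0)-p(0))/t_0\ge1/4$. Thus $t_c<t_0$.

Now fix $t\in(t_c,t_0)$. Every point of $[t,t_0]$ has an unstable polymer, and instability of a given polymer is an open condition. By compactness, the number $n$ of Lemma \ref{lem:boot} is bounded on $[t,t_0]$. So for large $L$, the continuous function $q_L$ takes no value in $(\theta/2,\theta]$ on this interval. Since $q_L(t_0)\le\theta$, it follows that $q_L(t)\le\theta/2$. By Lemma \ref{lem:rigid}, the mean density under $\PP$ is at least $0.55(1-\theta)^2\ge1/2$. Convexity gives $p'(t+)\ge1/2$, and letting $t\downarrow t_c$ gives $p'(t_c+)\ge1/2$.

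Put $\mu_c=t_c-3\beta$. There is at most one point at which $p'$ jumps across $1/4$, so $\mu_c$ does not depend on $\kappa$. Since $|t_c|\le\kappa\beta$ and $\kappa$ can be taken arbitrarily small, $\mu_c/\beta\to-3$.
\end{proof}

\subsection{Proofs of auxiliary lemmas}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:excess}]
(i) By the law of cosines, two bonds at a particle form an angle of at least $\arccos(3/4)>40^\circ$. If two bonds crossed, their ends would form a convex quadrilateral with sides at least $1$. One of its angles would be at least $90^\circ$, so one diagonal would have length at least $\sqrt2$. A further particle in a triangle of bonds would see one side under an angle of at least $120^\circ$, so this side would have length at least $\sqrt3$.

(ii) If an open sector has angle less than $\pi$, then the far ends of its two bonds are at distance at least $\sqrt2$. This is the longest side of the triangle that they form with $x$, so the angle exceeds $\pi/3$. Hence $0\le\psi_0\le3$. If $x$ has $d\ge1$ bonds, then the sum of $\frac3{2\pi}(\text{angle}-\pi/3)$ over all its sectors is $3-d/2$. By (i), every triangle of bonds gives three closed sectors, and their terms add up to zero. Therefore $\sum_x\psi_0(x)$ equals $3N$ minus the number of bonds, which proves the identity.

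(iii) An open sector of angle at least $70^\circ$ gives $\psi_0\ge1/12$. Suppose that $x$ has an open sector of angle $\alpha\in(60^\circ,70^\circ)$ between the bonds $xy$ and $xz$. Take $x=(0,0)$ and $y=(s,0)$, with $z$ in the upper half-plane. The sector at $y$ that lies above the bond $yx$ and borders on it is also open. Suppose that its angle $\alpha'$ is less than $70^\circ$, and let $yu$ be its other bond. Then
\[
z=(r\cos\alpha,\ r\sin\alpha),\qquad u=(s-r'\cos\alpha',\ r'\sin\alpha'),\qquad r,r',s\in[1,\sqrt2).
\]
The first coordinates differ by less than $0.74$ and the second by less than $0.47$. Hence $|u-z|<1$, so $u=z$. But then the sector at $x$ is closed, a contradiction. Thus $\psi_0(y)\ge1/12$. Finally, a particle with a bond of length outside $J$ has $\psi\ge\sigma$.
\end{proof}

By (i) and (iii), the particles within distance $\sqrt2$ of $k$ given incomplete particles have total excess at least $k/108$. For $k$ irregular particles, the bound is $k\sigma/9$.

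\begin{proof}[Proof of Lemma \ref{lem:rigid}]
Let $a=\min J$. The triangles at a particle of $D(y,4R-2)$ have all their sides in $J$, so their angles are $60^\circ+O(\delta)$. Such a particle therefore has six bonds, whose ends are within $O(\delta)$ of a regular hexagon of side $a$. Fit a triangular lattice of spacing $a$ to the hexagon of a particle within distance $1$ of $y$. Every lattice point in $D(y,3R)$ is reached by a lattice path of length $O(R)$ in $D(y,3.5R)$. Following this path from hexagon to hexagon, we find a particle within $O(R^2\delta)$ of the lattice point, and its bonds lead to the particles near the six neighboring lattice points. For small $\delta$, the error is less than $\eta/4$. Every point of the plane is within $a/\sqrt3<0.82$ of the lattice, so $D(y,2R)$ has no room for further particles.

The lattice has density at least $1/\sqrt3>0.57$. Hence $D(y,R)$ contains at least $0.55\pi R^2$ particles. Integrating over the perfect points of a block proves the last claim.
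\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:peierls}]
Let $M$ be the union of the closed unit disks around the particles. At a complete particle, consecutive bonds form angles less than $90^\circ$. A bond of length $s<\sqrt2$ covers, with the open unit disk around its far end, an arc of half-angle $\arccos(s/2)>45^\circ$ of the unit circle around the particle. So this circle lies in the interior of $M$. Hence the boundary of $M$ lies on the unit circles around incomplete particles.

Let $Q$ be a square of $2\times2$ blocks that contains a block of spin $1$ and a block $j$ of another spin. All four blocks of $Q$ are incorrect. We claim that
\begin{equation}\label{eq:Q}
\cE_Q\ge9c_1\sqrt\theta\,\ell .
\end{equation}
The non-perfect points of $j$ have area more than $\theta\ell^2$. Those within $5R$ of its boundary have area at most $\theta\ell^2/4$. Let $k$ be the number of irregular particles in $j$ at distance more than $R$ from its boundary. If $16\pi R^2k\ge\theta\ell^2/4$, then $\cE_Q\ge k\sigma/9\ge\ell$ because $\ell$ is large.

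Otherwise, let $Q'$ be the set of points of $Q$ at distance more than $5$ from its boundary. Then $Q'\setminus M$ has area at least $\theta\ell^2/2$, while the block of spin $1$ shows that $Q'\cap M$ has area at least $\ell^2/2$. By the relative isoperimetric inequality in a square, the boundary of $M$ in $Q'$ has length at least $\sqrt\theta\,\ell/C$. So at least $\sqrt\theta\,\ell/C$ incomplete particles lie within distance $1$ of $Q'$, and \eqref{eq:Q} follows. In both cases, one of the particles counted in $\cE_Q$ has $\psi\ge\sigma$.

Every block of spin $1$ in $\Gamma$ lies in such a square $Q\subset\Gamma$. Summing \eqref{eq:Q} over these blocks counts each particle at most $9$ times. This proves the second inequality.

If a non-empty block has no irregular particle within distance $1$, then it is contained in $M$, so it has spin $1$. Hence a block of spin $*$ is within distance $3$ of a particle with $\psi\ge\sigma$, and the $3\times3$ square around the block lies in its contour. Every block of $\Gamma$ either is equal or adjacent to a block of spin $*$, or lies in a square $Q$ as above. So the $5\times5$ square around it contains a particle with $\psi\ge\sigma$ that is counted in $\cE_\Gamma$. This proves the first inequality.
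\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:start}]
Let $t=t_0$, $a=\min J$ and $\rho_a=2/(\sqrt3a^2)>0.57$. By (A3), the interval $J$ contains an open interval on which $v<-1+\kappa\delta$. Take a triangular lattice with spacing in this interval, in a square slightly smaller than $T$. Place one particle in a sufficiently small disk around each lattice point. Away from the boundary, the excess is at most $3\kappa\delta$ per particle, and the density is at least $(1-2\delta)\rho_a$. The radius of the disks does not depend on $\beta$. Hence, for large $\beta$ and $L$,
\[
\log Z_T\ge(1-7\delta)\rho_a\,t_0\area(T).
\]
In particular, $p(t_0)\ge t_0/2$. Jensen's inequality gives $\log Z_T\le t_0\E N-\beta\,\E\cE+\area(T)$. Consequently,
\[
\E N\ge(1-8\delta)\rho_a\area(T),\qquad\E\cE\le3\kappa\area(T).
\]
The probability that an irregular particle lies within distance $3$ of a given block is therefore at most $C\kappa\ell^2/\sigma\le\delta$.

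Without such a particle, the block is empty or has spin $1$, as in the previous proof. Each of its particles is then a vertex of six triangles of area at least $(1-C\delta)\sqrt3a^2/4$, and these triangles do not overlap. So the block contains at most $(1+C\delta)\rho_a\ell^2$ particles. Thus
\[
(1-8\delta)\rho_a\le(1-q_L(t_0))(1+C\delta)\rho_a+2\delta ,
\]
which gives $q_L(t_0)\le C\delta\le\theta$.
\end{proof}

\section{Proof of Proposition \ref{prop:fill}}\label{sec:fill}

We prove the proposition by completing each configuration in $S$ to a configuration on the torus. The seam between the two parts is provided by the following lemma, which is proved in Section \ref{sec:glue}. A triangular lattice may be translated and rotated arbitrarily.

\begin{lemma}[Gluing]\label{lem:glue}
For every $\theta>0$, there are $\eta>0$ and $W\ge200$ with the following property. Let $1.3\le\la\le\sqrt2$, and let $\cL_-$ and $\cL_+$ be triangular lattices with spacings in $[1,\la]$. Then there is a disjoint union $X=X_-\cup X_0\cup X_+$ with $X_\pm\subset\cL_\pm$ that satisfies (i)--(iii) below. Call a pair of points of $X$ \emph{old} if both lie in $X_-$ or both lie in $X_+$, and \emph{new} otherwise. A \emph{link} is an old pair of lattice neighbors or a new pair at distance at most $\la-\eta$.
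\begin{enumerate}
\item[(i)] Below height $-W$, the sets $X$, $X_-$ and $\cL_-$ coincide. Above height $W$, the sets $X$, $X_+$ and $\cL_+$ coincide.
\item[(ii)] Every new pair is at distance at least $1+\eta$.
\item[(iii)] Every vertical strip of width $R\ge W$ contains at most $\theta R$ points of $X$ that are not surrounded by triangles of links.
\end{enumerate}
\end{lemma}

We take $\eta$ and $W$ from this lemma and put $R=W/\theta$. We require that $\delta\le\theta/W$, that $\delta$ is small enough for Lemmas \ref{lem:rigid} and \ref{lem:start}, and that $\ell\ge R/\theta$.

Fix $S\subset T$, and write $U=T\setminus S$, $B=\partial S$ and $U^+=U\cup B$. For a packing $\om'$ in $U^+$, let $m(\om')$ be the number of blocks of $B$ that do not have spin $1$ for $\om'$.

\begin{lemma}[Joining two packings]\label{lem:join}
Let $\om$ be a packing in $S$ for which all blocks of $B$ have spin $1$, and let $\om'$ be a packing in $U^+$. Then there are subsets $\xi\subset\om$ and $\xi'\subset\om'$, obtained by deleting only particles in $B$, and disjoint disks of radius $\eta/4$ in $B$, with the following property. If $\xi''$ consists of one point from each disk, then $\xi\cup\xi'\cup\xi''$ is a packing and
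\[
\cE(\xi\cup\xi'\cup\xi'')\le\cE_S(\om)+\cE_{U^+}(\om')+C\ell\,\big(\theta|B|+m(\om')\big).
\]
\end{lemma}

\begin{lemma}[Shearer's inequality]\label{lem:shearer}
Let $\PP_A$ be the marginal of $\PP$ on a set $A$ of blocks, and put $h(A)=\E\log(\mathrm d\PP_A/\mathrm d\om)$. Then $h(A)\le|A|L^{-2}h(T)$.
\end{lemma}

Both lemmas are proved in Section \ref{sec:aux2}.

\begin{proof}[Proof of Proposition \ref{prop:fill}]
Consider the integral
\[
\mathcal I=\int\!\!\int\sum_{\xi,\xi'}\int F(\xi\cup\xi'\cup\xi'')\dd\xi''\dd\om'\dd\om .
\]
Here $\om$, $\om'$ and $\xi''$ range over all configurations in $S$, $U^+$ and $B$, respectively. The sum is over all $\xi\subset\om$ and $\xi'\subset\om'$ obtained by deleting particles in $B$. Integrating out the deleted particles gives the factor $e^{2\ell^2|B|}$. In the remaining integral, each particle in $B$ can belong to $\xi$, $\xi'$ or $\xi''$. Therefore
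\begin{equation}\label{eq:Iup}
\mathcal I\le e^{2\ell^2|B|}\,3^{2\ell^2|B|}\,Z_T .
\end{equation}

For a lower bound, we keep only the pairs $(\om,\om')$ of Lemma \ref{lem:join}, and for each of them only the term given by that lemma. There are at most $2\ell^2|B|$ disks, and the total number of particles changes by at most $4\ell^2|B|$. Hence
\begin{equation}\label{eq:Ilow}
\mathcal I\ge\Big(\frac{\pi\eta^2}{16}\Big)^{2\ell^2|B|}e^{-4\ell^2\kappa\beta|B|-C\theta\beta\ell|B|}\;Y(S)\int F_{U^+}(\om')\,e^{-C\beta\ell\,m(\om')}\dd\om' .
\end{equation}

We apply Jensen's inequality to the last integral, with $\om'$ distributed according to $\PP_{U^+}$. The measure $\PP$ is translation invariant, $\psi\ge0$, and $\E m=q_L(t)|B|\le\theta|B|$. Together with Lemma \ref{lem:shearer}, this shows that the logarithm of the integral is at least
\[
\frac{|U^+|}{L^2}\big(t\,\E N-\beta\,\E\cE-h(T)\big)-C\theta\beta\ell|B| .
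\]
The bracket equals $\log Z_T=p_LL^2\ge0$, so the first term is at least $p_L|U|$. Since $\kappa$ is small and $\beta$ is large, the remaining factors in \eqref{eq:Iup} and \eqref{eq:Ilow} are also of the form $e^{O(\theta\beta\ell|B|)}$, with an absolute constant. We conclude that
\[
Y(S)\,e^{p_L|U|}\le e^{p_LL^2+C_1\theta\beta\ell|B|}. \qedhere
\]
\end{proof}

\subsection{Proofs of auxiliary lemmas}\label{sec:aux2}

\begin{proof}[Proof of Lemma \ref{lem:join}]
We may assume that $B\neq\emptyset$. Write $m=m(\om')$, and let $d(x)$ be the distance from $x$ to $U$ in the maximum norm. For $u\in[\ell/8,\ell/4]$, the level set $\Sigma_u=\{d=u\}$ lies in $B$. It consists of horizontal and vertical segments on lines at distance $u$ from the grid lines. Its length is at most $4\ell|B|$, and it has at most $4|B|$ corners.

The points of $B$ that fail to be perfect for $\om$ or for $\om'$ have area at most $\ell^2(2\theta|B|+m)$. By Fubini's theorem, we can fix $u$ such that these points occupy a length of at most $8\ell(2\theta|B|+m)$ of $\Sigma_u$. Cut the straight pieces of $\Sigma_u$ into segments of length $R$ and remainders. Call such a segment \emph{good} if it is farther than $3R$ from all corners and contains a point that is perfect for both packings. The rest of $\Sigma_u$ is the \emph{bad part}. Since $R\le\theta\ell$, its length is at most $C\ell(\theta|B|+m)$.

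Around each good segment, take the rectangle that extends a distance $2W+4$ to both sides. These rectangles have disjoint interiors. Outside them, we keep the particles of $\om$ with $d>u+1$ and those of $\om'$ with $d<u-1$.

Each rectangle, enlarged by $4$, lies within distance $2R$ of a point that is perfect for both packings. Lemma \ref{lem:rigid} gives two lattices with spacings in $J\subset[r_1,r_2]$ that approximate $\om$ and $\om'$ there. We apply Lemma \ref{lem:glue} with $\la=r_2/r_1$, with $r_1$ as the unit of length and with the segment as the horizontal axis. Here $\cL_-$ is the lattice of $\om$, and the side $d>u$ is the lower one. Inside the rectangle, we replace the points of $X_-$ by the corresponding particles of $\om$, those of $X_+$ by the corresponding particles of $\om'$, and those of $X_0$ by disks of radius $\eta/4$. By (i), this agrees with the outside near the long sides. Finally, we delete all particles and disks whose centers are within distance $1$ of a short side.

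Choose one point in each disk. Each distance differs from the corresponding one in $X$ by at most $\eta/2$. So any two particles that do not both come from $\om$ or both from $\om'$ are at distance more than $r_1$, and we have a packing. Old links are bonds of $\om$ or $\om'$. New links have their length in $(r_1,r_2)$.

Every retained particle of $\om$ is counted in $\cE_S(\om)$, and every retained particle of $\om'$ is counted in $\cE_{U^+}(\om')$. We compare the excess of each particle with its previous excess, which we take to be $0$ for the points of $\xi''$. There are three cases.
\begin{itemize}
\item The particle is within distance $4$ of the bad part or of a short side, or it corresponds to a point of $X$ that is not surrounded by triangles of links. Its excess grows by at most $7$. Indeed, $\psi_0\le3$, and each of its at most $8$ new bonds has $v\le0$ by (A2). The number of such particles is at most $C\ell(\theta|B|+m)$, plus $C(W+\theta R)$ for each rectangle.
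\item It is any other particle in a rectangle. Then it is complete, and by Lemma \ref{lem:excess}(i) its bonds are exactly its links. Its excess grows by at most $4\delta$ by (A2). There are at most $CWR$ such particles in each rectangle.
\item In all other cases, the particles within distance $\sqrt2$ are unchanged, and so is the excess.
\end{itemize}
There are at most $4\ell|B|/R$ rectangles. Since $W=\theta R$ and $\delta W\le\theta$, the total increase is at most $C\ell(\theta|B|+m)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:shearer}]
Order the blocks of $T$. The Lebesgue--Poisson measure is a product over the blocks. By the chain rule, $h(A)$ is therefore the sum, over $j\in A$, of the conditional relative entropy of block $j$ given the earlier blocks of $A$. By convexity, conditioning on all earlier blocks of $T$ can only increase this term. Thus $h(A)\le\sum_{j\in A}h_j$, where the numbers $h_j$ do not depend on $A$ and add up to $h(T)$. Sum this inequality over the $L^2$ translates of $A$. They all have the same value of $h$, and they cover every block exactly $|A|$ times.
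\end{proof}

\section{Proof of Lemma \ref{lem:glue}}\label{sec:glue}

Throughout this section, $0<\eta\le0.001$. Separation will follow from a simple observation. \emph{In a triangulation of the plane with all edge lengths in $[1,\sqrt2]$, non-adjacent vertices are at distance at least $\sqrt2$.} Indeed, no triangle is obtuse, so the triangulation is a Delaunay triangulation \cite[Chapter 1]{Ed}. Hence, if $x$ and $y$ are not adjacent, the closed disk with diameter $xy$ contains another vertex $u$, and $|x-y|^2\ge|x-u|^2+|u-y|^2$. By induction on the distance, both terms on the right are at least $1$.

A \emph{row} is a sequence $x=(x_j)_{j\in\Z}$ of points in the plane, regarded as a polygonal line. It is \emph{straight with spacing $s$} if all its increments $x_{j+1}-x_j$ equal $(s,0)$. Two rows are \emph{joined} if the strip between them is triangulated, without further vertices on the two rows, and all edges not on these rows have their length in $[1+\eta,\la-\eta]$.

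Let $\cK$ be the convex hull of the vectors
\[
(1+\eta,0),\qquad(\la-\eta,0),\qquad(1.25,\pm0.24),\qquad(1.01,\pm0.26).
\]
Every $e\in\cK$ satisfies
\begin{equation}\label{eq:K}
1+\eta\le|e|\le\la-\eta,\qquad1.003\le\big|(0,1)\pm e/2\big|\le1.283 .
\end{equation}
The upper bounds need only be checked at the listed vectors, by convexity. The lower bounds hold because the first coordinate of $e$ is at least $1+\eta$ and the second is at most $0.26$ in absolute value.

We use three lemmas, which are proved in Section \ref{sec:aux3}. They straighten a row, change the spacing of a row, and connect two lattices along a common row direction.

\begin{lemma}[Straightening]\label{lem:straight}
Let $s\in[1+\eta,\la-\eta]$. Let $x$ be a row with increments in $\cK$ such that $|x_j-x_0-(js,0)|\le10$ for all $j$. Then $x$ can be joined to every straight row with spacing $s$ whose height differs from that of $x_0$ by at least $H_0:=6000$.
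\end{lemma}

\begin{lemma}[Changing the spacing]\label{lem:spacing}
There is $H_1=H_1(\eta)$ such that any two straight rows with spacings in $[1+2\eta,\la-2\eta]$ and at distance at least $H_1$ can be joined.
\end{lemma}

Call a lattice \emph{admissible} if it is the vertex set of a tiling by the translates of a triangle and of its point reflection, where the triangle has side lengths in $[1,\la]$. The directions of the three sides are its \emph{row directions}, and lattice neighbors are the ends of a side.

\begin{lemma}[A common row direction]\label{lem:common}
There is $W_0=W_0(\eta)$ with the following property. If the horizontal direction is a row direction of two admissible lattices, then there is a set $X$ for these lattices that satisfies (i) of Lemma \ref{lem:glue} with $W_0$ in place of $W$, and satisfies (ii). In a vertical strip of any width $r$, at most $C(\eta r+1)$ of its points are not surrounded by triangles of links.
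\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:glue}]
The three row directions of $\cL_+$ arise from those of $\cL_-$ by a rotation through an angle $3\varphi$ with $|\varphi|\le10^\circ$. Rotate the three directions by $\varphi$ one at a time, and do this three times. At every stage, the three directions form a triangle with angles in $[50^\circ,70^\circ]$. Scale it so that its shortest side is $1.03$. Its longest side is then at most $1.03\sin70^\circ/\sin50^\circ<1.27$. We obtain admissible lattices
\[
\cL_-=\cL_0,\ \cL_1,\ \dots,\ \cL_9=\cL_+ ,
\]
in which $\cL_{i-1}$ and $\cL_i$ have two row directions in common. The edges of $\cL_1,\dots,\cL_8$ have lengths in $[1.03,1.27]$.

Put $M_0=W_0/\eta$. For $1\le i\le9$, write $(M_0,0)$ as the sum of two vectors in the common directions of $\cL_{i-1}$ and $\cL_i$. Both have length at most $M_0/\sin50^\circ<1.31M_0$. Repeating these two steps gives a periodic staircase, which we start at height $4iM_0$. The nine staircases divide the plane into ten layers, and we fill the layers with $\cL_0,\dots,\cL_9$ from bottom to top.

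Within distance $W_0$ of each side of a staircase, we use instead the set that Lemma \ref{lem:common} provides for the line through this side. We then remove all points within distance $12W_0$ of a corner. Two points on different sides of a staircase that are at most $3W_0$ apart are connected by a piece of the staircase of length at most $6W_0/\sin50^\circ<8W_0$, and this piece contains a corner. So, outside the removed disks, the $(W_0+2)$-neighborhoods of different sides are disjoint. Every remaining point therefore sees, up to distance $2$, a subset of a single lattice or of a single set from Lemma \ref{lem:common}.

Let $X_-$ and $X_+$ be the remaining points of $\cL_0$ and $\cL_9$, and let $X_0$ consist of all other points. Then (ii) holds, and (i) holds with $W=40M_0$. In one period, the staircases have total length at most $CM_0$ and at most $18$ corners. So the number of points per period that are not surrounded by triangles of links is at most $C(\eta M_0+W_0)\le C\eta M_0$. This gives (iii) if $\eta$ is a sufficiently small multiple of $\theta$.
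\end{proof}

\subsection{Proofs of auxiliary lemmas}\label{sec:aux3}

\begin{proof}[Proof of Lemma \ref{lem:straight}]
By symmetry, assume that the straight row $y$ lies above $x$. Let $K\ge6000$ be the integer part of its height above $x_0$. Put $\bar y=y-(Ks/2,K)$, and shift the indices so that $|\bar y_0-x_0|\le2$. Then $|\bar y_j-x_j|\le12$ for all $j$. Let $\cA$ be the averaging operator $(\cA x)_j=(x_j+x_{j+1})/2$, and define the rows
\[
x^k=\cA^k\Big(\big(1-\tfrac kK\big)x+\tfrac kK\,\bar y\Big)+(0,k),\qquad0\le k\le K .
\]
We have $x^0=x$ and $x^K=y$. All increments of all these rows lie in $\cK$, by convexity. Moreover,
\[
x^{k+1}-\cA x^k-(0,1)=K^{-1}\cA^{k+1}(\bar y-x),
\]
and each term of the right-hand side has length at most $0.002$. Connect $x^{k+1}_j$ to $x^k_j$ and $x^k_{j+1}$. These edges point alternately up to the right and up to the left, so they triangulate the strip between the two rows. By \eqref{eq:K}, their lengths lie in $[1.001,1.285]$.
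\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spacing}]
It suffices to join rows with spacings $s>s'$ and $s-s'\le\eta/4$, at any distance beyond an absolute constant. The general case follows by stacking at most $2/\eta$ such strips, and equal spacings are covered by Lemma \ref{lem:straight}. By symmetry, assume that the row with spacing $s$ is the lower one.

We first describe the core of a dislocation. It consists of two polygonal lines,
\[
\begin{array}{lccccc}
\text{upper:}&(-2.02,1),&(-1.01,1),&(0,1.26),&(1.01,1),&(2.02,1),\\[2pt]
\text{lower:}&(-2.53,0),&(-1.25,0),&(0,0.24),&(1.25,0),&(2.53,0),
\end{array}
\]
connected by the following edges and their mirror images:
\[
\begin{array}{c|c|c}
\text{lower end}&\text{upper end}&\text{squared length}\\\hline
(0,0.24)&(0,1.26)&1.0404\\
(0,0.24)&(1.01,1)&1.5977\\
(1.25,0)&(1.01,1)&1.0576\\
(1.25,0)&(2.02,1)&1.5929\\
(2.53,0)&(2.02,1)&1.2601
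\end{array}
\]
All these lengths lie in $[1.001,1.299]$, and the increments of both lines lie in $\cK$.

Given an integer $m\ge4/\eta-1$, extend the lower line to the right by $m-4$ horizontal edges of length
\[
s''=s+\frac{4s-5.06}{m-4}\in[s-\eta,s+\eta].
\]
Above the midpoint of each of these edges, add a vertex at height $1$ to the upper line, and connect it to both ends of the edge. The connecting edges have lengths in $[1.11,1.23]$. The resulting \emph{piece} has width $ms$, with $m$ lower edges and $m+1$ upper vertices. Pieces can be placed side by side. The additional increments are $(s'',0)$ and $(0.51+s''/2,0)$, which lie in $\cK$.

Put $M_1=s'/(s-s')\ge4/\eta$, and place side by side the pieces with
\[
m_i=\lfloor(i+1)M_1\rfloor-\lfloor iM_1\rfloor,\qquad i\in\Z .
\]
This gives two joined rows with increments in $\cK$. We check that they stay close to straight rows with spacings $s$ and $s'$. For the lower row, the error vanishes at the ends of the pieces. For the upper row, the error accumulated over a piece is $(m_i+1)s'-m_is=(s-s')(M_1-m_i)$, and any sum of consecutive such terms is at most $\eta$ in absolute value. Within a piece, the error is less than $5$, because $(m_i-4)|s''-s|\le1.06$ and $m_i(s-s')\le s'+\eta$. So Lemma \ref{lem:straight} joins the lower row to the given row with spacing $s$, and the upper row to the given row with spacing $s'$.
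\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:common}]
Put $W_0=H_0+H_1+10$. Keep the first lattice up to a row at a height in $[-W_0,-W_0+2]$, and the second from a row at a height in $[W_0-2,W_0]$ on. If both rows have their spacing in $[1+2\eta,\la-2\eta]$, we join them by Lemma \ref{lem:spacing}. This triangulates the whole plane. All points are surrounded by triangles of links, and (ii) follows from the observation at the start of this section.

Otherwise, suppose for instance that the lower row $x$ has a spacing $s$ outside this range. Let $s^*$ be the nearest value in the range, so that $|s-s^*|\le2\eta$. Fix a straight row $y$ with spacing $s^*$ at height $H_0$ above $x$. Divide the horizontal axis into intervals of length $0.01/\eta$. Over one such interval, enlarged by $2$ on both sides, $x$ is within $0.03$ of a straight row $\tilde x$ with spacing $s^*$ at the same height. Join $\tilde x$ to $y$ as in the proof of Lemma \ref{lem:straight}. Keep those intermediate vertices that lie over the interval, at horizontal distance at least $1$ from its ends.

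Since $\tilde x$ is straight, the edges leaving it have lengths in $[1.11,1.23]$. They remain links when $\tilde x$ is replaced by $x$. All other distances from an intermediate vertex to the lower lattice exceed $1.3$, and vertices over different intervals are at least $2$ apart. So (ii) is preserved. Only points near the vertical lines through the ends of the intervals can fail to be surrounded by triangles of links. There are at most $CH_0$ of them per interval, and $H_0$ is an absolute constant.

We treat the upper row in the same way if necessary, and we join the two resulting rows by Lemma \ref{lem:spacing}.
\end{proof}

\section{Proof of Corollary \ref{cor:can}}\label{sec:cor}

(a) The interval $[\rho_-,\rho_+]$ is the subdifferential of $p$ at $\mu_c$, and $f$ is the Legendre transform of $p$.

(b) Choose points $\mu_k\uparrow\mu_c$ at which $p$ is differentiable. Choose tori that grow so fast that the mean densities of their grand-canonical measures at $\mu_k$ converge to $\rho_-$. Inserting a particle lowers $H$ by at most $8$, so the local densities of these measures are uniformly bounded. Hence a subsequence converges on all bounded local observables, see \cite{De}. The limit $P_-$ is stationary. It has intensity $\rho_-$, because the number of particles in a bounded set is bounded. It satisfies the DLR equations at $\mu_c$, because the Gibbs kernels are local and converge uniformly as $\mu_k\to\mu_c$. Taking $\mu_k\downarrow\mu_c$ gives $P_+$.

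(c) We compare two canonical partition functions on $W_n$. For the numerator, keep only the configurations with the prescribed numbers of points in the two halves, all at distance at least $1$ from the boundaries of the halves. The halves then do not interact. By (a), the weight of these configurations is
\[
\exp\Big(-\tfrac12\big(f(\rho+x)+f(\rho-x)\big)\area(W_n)+o(n)\Big)=\exp\big(-f(\rho)\area(W_n)+o(n)\big).
\]
The denominator is at most $e^{-\mu_cn}$ times the grand-canonical partition function of $W_n$ at $\mu_c$. By (a) again, this is $\exp(-f(\rho)\area(W_n)+o(n))$. The ratio is therefore at least $e^{-o(n)}$. \qed

\end{document}
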